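\documentclass[reqno,11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\def\smallsection#1{\smallskip\noindent\textbf{#1}.}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\newcommand{\htr}{\widehat{\tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Hofstadter butterflies for matrix-valued operators]
{Hofstadter butterflies for matrix-valued quasi-periodic operators and moir\'e heterostructures}
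\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a matrix-valued quasi-periodic operator of finite range has Cantor spectrum for almost every frequency, provided its coefficients are algebraic numbers and its band structure at frequency zero passes a finite algebraic test. Nothing is assumed about the size of the coupling or the Lyapunov exponents. For arbitrary coefficients we obtain Cantor spectrum at generic frequencies and, in one-parameter families, at almost every frequency outside a countable set of parameters. The results apply to the Dirac-Harper model of strained bilayer graphene with both tunneling terms present, on both sides of its metal/insulator transition. An interval in the spectrum is shown to force bands to touch, up to superexponentially small errors, at many rational frequencies with prime denominator $N$. Reduction modulo $N$ shows that this is impossible.
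\end{abstract}

\maketitle

\section{Introduction}

An electron in two stacked and strained honeycomb layers sees two competing periods, that of the atoms and that of the moir\'e pattern. Timmel and Mele \cite{TM} described this situation by a $4\times4$ tight-binding Hamiltonian, the Dirac-Harper model. The reciprocal moir\'e length plays the role that the magnetic flux has in Hofstadter's problem \cite{Ho}, and plotting the spectrum against it produces a butterfly. The mathematical content of such a picture is that the spectrum is a Cantor set at irrational frequencies.

For scalar operators this question has a long history. After \cite{BS,CEY,P} and many other works, Avila and Jitomirskaya \cite{AJ} settled it for the almost Mathieu operator. For analytic potentials, Cantor spectrum was obtained by Eliasson \cite{E} for generic small potentials, and by Goldstein and Schlag \cite{GS} for almost every frequency when the Lyapunov exponent is positive. Ge, Jitomirskaya and You recently reached all irrational frequencies, both for operators of Type~I \cite{GJY1} and for positive Lyapunov exponent \cite{GJY2}. Han, Schlag and Yang \cite{HSY} gave another proof of the latter result at Diophantine frequencies. A counterexample of Argentieri and Avila, reported in \cite{GJY1}, shows that general analytic potentials require some restriction on the frequency.

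Much less is known for matrix-valued operators. Localization is well developed \cite{K,HS}, but the results on Cantor spectrum that we know of, such as \cite{BHJ,HSW}, concern special models governed by $2\times2$ transfer matrices. Becker, Ge and Wittsten \cite{BGW} proved that the Dirac-Harper model is metallic at weak coupling and insulating at strong coupling. They obtained its Cantor spectrum only in the anti-chiral limit at two values of the transversal momentum, where it is a sum of almost Mathieu operators, and they point out the lack of methods beyond the scalar case. There are two obstacles. With several channels, zero and positive Lyapunov exponents coexist, so that neither reducibility nor localization is available in general. Moreover, no Wronskian argument prevents two bands from crossing. In this article we replace both tools by an arithmetic argument.

\smallsection{Notation}
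We write $\CC^*=\CC\setminus\{0\}$ and $z^\gamma=z_1^jz_2^k$ for $\gamma=(j,k)\in\ZZ^2$. Integrals over unit circles are normalized, and $|\cA|$ is the Lebesgue measure of $\cA\subset\RR$. The letter $N$ denotes an odd prime. Constants $C,c>0$ may change from line to line, but never depend on the quantities $N,p,K,\ell$ below.

\subsection{Main results and organization of the article}

A \emph{symbol} is a finite sum $h(z)=\sum_\gamma h_\gamma z^\gamma$ with $h_\gamma\in\CC^{m\times m}$ and $h_{-\gamma}=h_\gamma^*$. For a frequency $\alpha\in\RR$ and a phase $x\in\RR$ it defines the self-adjoint operator
\begin{equation}\label{eq:H}
(H_{\alpha,x}\psi)_n=\sum_{(j,k)\in\ZZ^2}h_{(j,k)}\,e^{2\pi ij(x+(n+k/2)\alpha)}\,\psi_{n+k}
\end{equation}
on $\ell^2(\ZZ;\CC^m)$. These are the block Jacobi operators of finite range with trigonometric polynomial coefficients. Equivalently, they are the fibers of $m$-band tight-binding models on $\ZZ^2$ with magnetic flux $\alpha$. We put $\Sigma(\alpha)=\bigcup_x\Spec H_{\alpha,x}$. For irrational $\alpha$ all sets in this union coincide.

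Our hypotheses only involve the matrix $h(z)$ and its characteristic polynomial $P^\circ(E,z)=\det(E-h(z))$.

\begin{assumption}\label{ass}
\leavevmode
\begin{itemize}
\item[(A)] The system $P^\circ=\partial_{z_1}P^\circ=\partial_{z_2}P^\circ=0$ has only finitely many solutions in $\CC\times(\CC^*)^2$.
\item[(B)] The convex hull of $\{\gamma:h_\gamma\neq0\}$ has a vertex $\gamma_0\ne0$ such that $h_{\gamma_0}$ has $m$ distinct non-zero eigenvalues.
\end{itemize}
\end{assumption}

Condition (A) says that the critical points and touching points of the complexified bands are isolated. It excludes, for instance, symbols that depend on one variable only, whose spectrum consists of intervals. We call $h$ \emph{algebraic} if all entries of all $h_\gamma$ are algebraic numbers.

\begin{theo}\label{theo:main}
Let $h$ satisfy Assumption \ref{ass}.
\begin{itemize}
\item[(i)] If $h$ is algebraic, then $\Sigma(\alpha)$ is a Cantor set for Lebesgue almost every $\alpha$.
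\item[(ii)] For arbitrary coefficients, $\Sigma(\alpha)$ is a Cantor set for a residual set of $\alpha$.
\end{itemize}
\end{theo}

Let $\Omega$ be the set of irrational $\alpha$ such that $\Sigma(\alpha)$ is a Cantor set for \emph{every} algebraic symbol satisfying Assumption \ref{ass}. There are countably many such symbols, so $\Omega$ is residual and has full measure. The same set of frequencies serves for most transcendental coefficients.

\begin{theo}\label{theo:family}
Let $h^\lambda$ be symbols depending real-analytically on $\lambda$ in an open set $\Lambda\subset\RR^l$. Suppose that they are supported in a fixed convex polygon with a vertex $\gamma_0\neq0$ at which $h^\lambda_{\gamma_0}$ is always invertible. Suppose also that $h^\lambda$ is algebraic and satisfies Assumption \ref{ass} for a dense set of $\lambda$. Then for each $\alpha\in\Omega$ the spectrum is a Cantor set for all $\lambda$ outside a countable union of smooth hypersurfaces. In particular, the exceptional set has measure zero, and it is countable if $l=1$.
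\end{theo}

We turn to the Dirac-Harper model. With $\tau\psi_n=\psi_{n-1}$, $K_\theta=1+e^{-2\pi i\theta}(\tau+\tau^*)$ and
\[
U(x)=\tfrac13(1+2\cos2\pi x),\qquad U^\pm(x)=\tfrac13(1-\cos2\pi x\pm\sqrt3\sin2\pi x),
\]
it is the operator
\begin{equation}\label{eq:DH}
H_w(\theta,\vartheta)=\begin{pmatrix}
0&K_\theta&w_0U&w_1U^-\\
K_\theta^*&0&w_1U^+&w_0U\\
w_0U&w_1U^+&0&K_\theta\\
w_1U^-&w_0U&K_\theta^*&0\end{pmatrix}
\end{equation}
on $\ell^2(\ZZ;\CC^4)$, where $U,U^\pm$ are evaluated at $\vartheta+n/L$ and $L$ is the moir\'e length. This is the Hamiltonian of \cite{BGW} at the physical value $\phi=0$. We call $(w_0,w_1,\theta)$ \emph{admissible} if $w_0,w_1>0$, $4\theta\notin\ZZ$ and
\[
w_0/w_1\notin\big\{1,\ \tfrac{\sqrt3}2,\ |\sin2\pi\theta|,\ 2|\cos2\pi\theta|,\ 1\pm\cos2\pi\theta\big\}.
\]
This condition does not restrict the overall strength of the coupling.

\begin{theo}\label{theo:DH}
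Let $1/L\in\Omega$. The spectrum of \eqref{eq:DH} is a Cantor set
\begin{itemize}
\item[(i)] for every admissible triple with $w_0,w_1,e^{2\pi i\theta}$ algebraic;
\item[(ii)] for $(\rho w_0,\rho w_1,\theta)$, with $(w_0,w_1,\theta)$ as in {\rm(i)} and all but countably many $\rho>0$;
\item[(iii)] for almost every $(w_0,w_1,\theta)\in(0,\infty)^2\times\RR$.
\end{itemize}
In addition, every admissible triple has Cantor spectrum for a residual set of $L$.
\end{theo}

\begin{rem}
We do not know whether algebraicity can be dropped from Theorem \ref{theo:main}(i). Two limiting cases of \eqref{eq:DH} also remain open: (B) fails when $w_0=w_1$, and (A) fails in the chiral limit $w_0=0$. The anti-chiral limit is treated in Remark \ref{rem:ac}.
\end{rem}

The proof has three steps. If $\Sigma(\alpha)$ contains an interval, then a non-negative function $\Phi(E,\alpha)$, a sum of small Lyapunov exponents, vanishes on a subinterval. If this happens for a positive measure set of $\alpha$, then $\Phi$ is smaller than $e^{-KN}$, with $K$ arbitrarily large, at a fixed proportion of the rational frequencies with denominator $N$. At these frequencies a certain resultant, which detects touching bands, is extremely small. But this resultant is congruent, modulo a prime above $N$, to a power of its value at frequency zero. It is therefore non-zero, and the product of its conjugates cannot be that small.

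The idea of assuming an interval in order to gain regularity in the frequency, and then comparing with rational frequencies, comes from the Liouville part of \cite{AJ}, which builds on \cite{CEY}. The function $\Phi$ is modeled on Avila's stratification of the Lyapunov exponent \cite{A}. Galois conjugation was applied to Harper operators in \cite{DMY}, our congruence is an analogue of the $p$-curvature construction for differential operators \cite{Ko}, and conditions like (A) are familiar from the theory of Bloch varieties \cite{FS}.

\smallsection{Outline of article}
\begin{itemize}
\item Section \ref{sec:basic} introduces $\Phi$ and reduces the problem to the study of countably many closed sets of frequencies, see Proposition \ref{prop:window}.
\item Section \ref{sec:rat} defines the resultant and bounds it from below, see Proposition \ref{prop:lower}.
\item Section \ref{sec:almost} bounds it from above, see Propositions \ref{prop:flat} and \ref{prop:upper}.
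\item Section \ref{sec:cantor} contains the proofs of Theorems \ref{theo:main} and \ref{theo:family}.
\item Section \ref{sec:DH} verifies Assumption \ref{ass} for the Dirac-Harper model and for Schr\"odinger operators on strips.
\end{itemize}

\section{Basic properties of the model}\label{sec:basic}

\subsection{The rotation algebra}
Write \eqref{eq:H} as $H=\sum_\gamma h_\gamma T_\gamma$. The unitaries $T_\gamma$ satisfy
\begin{equation}\label{eq:weyl}
T_{(j,k)}T_{(j',k')}=e^{\pi i\alpha(kj'-jk')}T_{(j+j',k+k')}.
\end{equation}
Letting $x$ vary gives a faithful representation of the rotation algebra. We regard $H$ as an $m\times m$ matrix over this $C^*$-algebra. Its spectrum is then $\Sigma(\alpha)$, and $\htr(\sum a_\gamma T_\gamma)=\tr a_0$ is a faithful trace. Everything is $2$-periodic in $\alpha$.

The rotation algebras form a continuous field \cite{El,R}: the norm of a finite sum $X=\sum a_\gamma T_\gamma$ depends continuously on $\alpha$ and the $a_\gamma$. Applying this to $C-X^*X$ shows that invertibility of $X$ is an open condition and that $\|X^{-1}\|$ is continuous. By polynomial approximation, $\htr f(X)$ is continuous as well, if $X=X^*$ and $f$ is continuous near its spectrum.

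By \eqref{eq:weyl}, each $g\in\mathrm{SL}(2,\ZZ)$ defines a trace-preserving automorphism $T_\gamma\mapsto T_{g\gamma}$. The corresponding change of symbol preserves $\Sigma(\alpha)$, algebraicity and Assumption \ref{ass}. We may therefore assume that $h$ is in \emph{normal form}: the second coordinate of $\gamma_0$ is some $d\geq1$, and all other $\gamma=(j,k)$ in the support, except $-\gamma_0$, have $|k|<d$. In this section we use only the normal form and the invertibility of $h_{\gamma_0}$.

For $t\in\RR$ put $H^t=\sum e^{kt}h_{(j,k)}T_{(j,k)}$, so that $(H^t)^*=H^{-t}$. When $H^t-E$ is invertible, define
\[
\cL(E,t)=\tfrac12\htr\log\big((H^t-E)^*(H^t-E)\big).
\]
For $t=0$ we extend the definition to all $E\in\CC$ by $\cL(E,0)=\int\log|E-E'|\,d\nu(E')$, where $\nu$ is the density of states measure, $\int f\,d\nu=\htr f(H)$.

\subsection{Floquet exponents}
Let $\alpha=2p/N$ with $p\not\equiv0\bmod N$, and let $\zeta=e^{2\pi ip/N}$. Such frequencies are dense in $\RR$. On $\CC^{\ZZ/N\ZZ}$ let $(\mathsf U\psi)_n=\zeta^{2n}\psi_n$ and $(\mathsf S\psi)_n=\psi_{n+1}$. The Floquet matrices of $H$ are
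\[
h_N(z)=\sum_{\gamma=(j,k)}z^\gamma\zeta^{jk}\,h_\gamma\otimes\mathsf U^j\mathsf S^k,\qquad|z_1|=|z_2|=1,
\]
and $\htr$ is $N^{-1}\tr$ averaged over this torus. Those of $H^t$ are obtained by taking $|z_2|=e^t$. Conjugation by $\mathsf S$ and $\mathsf U$ multiplies $z_1$ and $z_2$, respectively, by primitive $N$-th roots of unity. Hence
\[
\det(E-h_N(z))=P(E,Z_1,Z_2),\qquad Z_1=z_1^N,\quad Z_2=z_2^N,
\]
where $P$ is a Laurent polynomial in $Z$ of degree bounded independently of $N$. As $\|h_N(z)\|\le C$ on the torus, the coefficients of $P$ and their $E$-derivatives are at most $e^{CN}$ for bounded $E$.

The extreme powers of $Z_2$ in $P$ are $Z_2^{\pm md}$. Their coefficients do not depend on $E$, and have modulus $|\det h_{\gamma_0}|^N$ when $|Z_1|=1$. Put $n=2md$, let $Y_1,\dots,Y_n$ be the roots of $P(E,Z_1,\cdot)$ ordered by increasing modulus, and let $t_i=t_i(E,Z_1)=N^{-1}\log|Y_i|$. Jensen's formula gives
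\begin{equation}\label{eq:jensen}
\cL(E,t)=\log|\det h_{\gamma_0}|-mdt+\int_{|Z_1|=1}\sum_{i=1}^n\max(t,t_i).
\end{equation}
Thus $\cL(E,\cdot)$ is convex, with slopes in $[-md,md]$. The element $H^t-E$ is invertible exactly when no $t_i(E,Z_1)$ equals $t$, and the slope at $t$ is then $\#\{i:t_i<t\}-md$. For real $E$ the polynomial $P$ is real on the torus, so $t_{n+1-i}=-t_i$.

\begin{lemm}\label{lem:Phi}
Let $\alpha,E\in\RR$ and $\delta>0$ be such that $H^\delta-E$ is invertible. Then $\cL(E,\cdot)$ is affine near $\delta$. Its slope is a locally constant integer $r\ge0$, which we call the index. Put
\[
\Phi(E,\alpha)=\cL(E,0)-\cL(E,\delta)+r\delta.
\]
\begin{itemize}
\item[(a)] We have $\Phi\geq0$ and $|\cL(E,\delta)-\cL(E,0)|\le md\,\delta$.
\item[(b)] If $H^t-E$ is invertible for all $t\in(0,\delta]$, then $\Phi=0$.
\item[(c)] If $r=0$, then $E\notin\Sigma(\alpha)$. If $r\ge1$ and $\Phi=0$, then $E\in\Sigma(\alpha)$.
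\end{itemize}
For $\alpha=2p/N$, exactly $2r$ of the $t_i$ lie in $(-\delta,\delta)$, and
\begin{equation}\label{eq:Phirat}
\Phi(E,\alpha)=\int_{|Z_1|=1}\sum_{0<t_i<\delta}t_i .
\end{equation}
\end{lemm}

\begin{proof}
The statements for $\alpha=2p/N$ at the end follow from \eqref{eq:jensen}. Near the given point, also for complex $E$, the difference quotients of $\cL$ in $t$ are continuous. They are integers for a dense set of $\alpha$, and hence equal to one constant integer $r$, which is non-negative by the symmetry of the $t_i$.

For (a), replace $E$ by $E+i\varepsilon$ with small $\varepsilon>0$. The inequalities hold for $\alpha=2p/N$ by convexity and the bound on the slopes. They extend to all nearby $\alpha$ by continuity, and we let $\varepsilon\downarrow0$ using monotone convergence. In case (b), $\cL(E,\cdot)$ is affine on $(0,\delta]$ and tends to $\cL(E,0)$ by (a).

If $r=0$, then at nearby frequencies $2p/N$ no $t_i$ lies in $[-\delta,\delta]$. The maximum principle for $(h_N(z)-E)^{-1}$ on the annulus $e^{-\delta}\le|z_2|\le e^\delta$ gives $\|(H-E)^{-1}\|\le\|(H^\delta-E)^{-1}\|$, and this bound passes to the limit. Finally, suppose $E\notin\Sigma(\alpha)$. There is $t>0$ such that at nearby frequencies $2p/N$ no $t_i$ lies in $[-t,t]$. Then \eqref{eq:Phirat} gives $\Phi\ge rt$, which also passes to the limit.
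\end{proof}

\subsection{Complexification of Lyapunov exponents}
For an integer $M$ let $h^{[M]}$ be obtained from $h$ by the substitution $(j,k)\mapsto(-k,j+Mk)$. For large $M$ this symbol is again in normal form, with the image of $\gamma_0$ as distinguished vertex. Only such $M$ are considered below.

\begin{lemm}\label{lem:AJS}
Let $\alpha$ be irrational and $E\in\RR$. For every sufficiently large $M$ there is $\delta>0$ such that, for the symbol $h^{[M]}$, the element $H^t-E$ is invertible for all $t\in(0,\delta]$.
\end{lemm}

\begin{proof}
The equation $H_{\alpha,x}\psi=E\psi$ for the symbol $h$ has invertible extreme coefficients. It is therefore described by a transfer matrix $A(x)\in\mathrm{GL}(n,\CC)$, which is entire and $1$-periodic. Let $L_1(y)\ge\dots\ge L_n(y)$ be the Lyapunov exponents of $A(\cdot-iy/2\pi)$. We use two results of Avila, Jitomirskaya and Sadel \cite[Theorems 1.2 and 1.4]{AJS}. Each sum $L_1+\dots+L_i$ is convex and piecewise affine in $y$. If it is affine near $y$ and $L_i(y)>L_{i+1}(y)$, then the cocycle at $y$ is $i$-dominated.

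Choose $y_0>0$ such that all $L_i$ are affine on $[0,y_0]$. Let $0<y<y_0$ and $t\notin\{L_1(y),\dots,L_n(y)\}$. The cocycle $e^{-t}A(\cdot-iy/2\pi)$ has a continuous invariant splitting into a bundle with positive exponents and a bundle with negative exponents. By unique ergodicity \cite{F} it is uniformly hyperbolic. Up to a constant conjugation, it is the transfer matrix of
\[
\sum e^{jy+kt}h_{(j,k)}T_{(j,k)}-E .
\]
Variation of constants shows that this operator is invertible, uniformly in $x$. If $M$ exceeds the absolute values of the slopes of all $L_i$ on $[0,y_0]$, then $L_i(s)\ne Ms$ for all $i$ and all small $s>0$. Taking $(y,t)=(s,Ms)$ proves the claim.
\end{proof}

Fix an irrational $\alpha$. Lemmas \ref{lem:Phi}(a) and \ref{lem:AJS} show that, near any real energy, $\cL(\cdot,0)$ is uniformly as close as we please to a continuous function. Hence $\cL(\cdot,0)$ is finite and continuous on $\RR$. It follows that $\nu$ has no atoms. Since $\htr$ is faithful,
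\begin{equation}\label{eq:perfect}
\Sigma(\alpha)\text{ has no isolated points for irrational }\alpha.
\end{equation}

\begin{defi}
A \emph{window} consists of an integer $M$, a rational $\delta>0$, and compact intervals $J,I$ with distinct rational endpoints and $|I|<1$, with the following property. For the symbol $h^{[M]}$, the element $H^\delta-E$ is invertible with index $r\geq1$ for all $(E,\alpha)\in J\times I$. The \emph{exceptional set} of the window is
\[
\cA=\Big\{\alpha\in I:\int_J\Phi(E,\alpha)\,dE=0\Big\}.
\]
\end{defi}

The set $\cA$ is closed, because $E'\mapsto\int_J\log|E-E'|\,dE$ is continuous. For each window we fix an open interval $\tilde I\supset I$ such that $H^\delta-E$ has a uniformly bounded inverse and index $r$ on $J\times\tilde I$.

\begin{prop}\label{prop:window}
If $\alpha$ is irrational and $\Sigma(\alpha)$ contains an interval, then $\alpha$ lies in the exceptional set of one of the countably many windows.
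\end{prop}

\begin{proof}
By Lemmas \ref{lem:AJS} and \ref{lem:Phi}(b),(c), the interval is covered by the countably many sets
\[
\{E: H^\delta-E\text{ is invertible for }h^{[M]},\ r\ge1,\ \Phi(E,\alpha)=0\},
\]
with $M$ large and $\delta$ rational. Since $\Phi(\cdot,\alpha)$ is continuous, each of them is a countable union of closed sets. By Baire's theorem one of them contains an interval $J$. The interval $I$ exists because invertibility is an open condition and $r$ is locally constant.
\end{proof}

\section{Rational frequencies and reduction modulo primes}\label{sec:rat}

In this section $h$ is in normal form and satisfies Assumption \ref{ass}. By (A) we can fix a root of unity $\xi$ that is not the $z_1$-coordinate of any solution of $P^\circ=\partial_{z_1}P^\circ=\partial_{z_2}P^\circ=0$. For $u\in\ZZ$ let $\mathcal D_u=Z_2\partial_{Z_2}+uZ_1\partial_{Z_1}$. At the frequency $2p/N$ define
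\[
F_u(E)=\Res_{Z_2}\big(Z_2^{md}P,\ Z_2^{md}\mathcal D_uP\big)\big|_{Z_1=\xi^N},
\]
the Sylvester resultant of two polynomials of formal degree $n$. In terms of the roots $Y_i$,
\begin{equation}\label{eq:Fu}
F_u(E)=b\prod_{i=1}^n(\mathcal D_uP)(E,\xi^N,Y_i),
\end{equation}
where $b\neq0$ is independent of $E$ and $|b|\le e^{CN}$. Let $F_u^\circ$ be defined in the same way from $P^\circ$, with $N$ replaced by $1$. The zeros of $F_0$ are the energies at which two roots $Y_i$ collide. Put $D=mn$.

\begin{lemm}\label{lem:degree}
We have $\deg F_u\le DN$ and $\deg F_u^\circ\le D=\deg F_0^\circ$. There is $u\in\ZZ$ such that $F_0^\circ$ and $F_u^\circ$ have no common zero.
\end{lemm}

\begin{proof}
Expanding the determinant shows that the coefficient of $Z_2^k$, in $P$ and in $\mathcal D_uP$, has degree at most $mN-|k|N/d$ in $E$. The extreme coefficients of $P$ are non-zero constants, so $|Y_i|^{\pm1}=O(|E|^{N/d})$ as $E\to\infty$. Each factor in \eqref{eq:Fu} is therefore $O(|E|^{mN})$. This gives both upper bounds.

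Let $\gamma_0=(j_0,d)$. As $\varepsilon\to0$,
\[
\varepsilon^{md}P^\circ(\varepsilon^{-d},\xi,v/\varepsilon)\longrightarrow\det(1-\xi^{j_0}v^dh_{\gamma_0}).
\]
By (B) the limit has $md$ simple non-zero roots $v$. Hence, for large $E$, there are $md$ large roots $z_2$ of $P^\circ(E,\xi,\cdot)$, and $|z_2\partial_{z_2}P^\circ|\asymp|E|^m$ at each of them. The same argument with $h_{-\gamma_0}=h_{\gamma_0}^*$ applies to the $md$ small roots. Thus $\deg F_0^\circ=D$.

There are finitely many pairs $(E,z_2)$ with $F_0^\circ(E)=P^\circ(E,\xi,z_2)=0$. By the choice of $\xi$, at each of them $\mathcal D_uP^\circ$ vanishes for at most one $u$. Any other integer $u$ has the required property.
\end{proof}

Fix such a $u$ and define
\[
\cR_p=\Res_E(F_0,F_u),\qquad\cR^\circ=\Res_E(F_0^\circ,F_u^\circ),
\]
with formal degrees $DN$ and $D$, respectively. Lemma \ref{lem:degree} says that $\cR^\circ\neq0$. The coefficients of $F_0$ and $F_u$ are at most $e^{CN}$, so Hadamard's inequality gives
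\begin{equation}\label{eq:had}
|\cR_p|\le e^{CN^2}.
\end{equation}

\begin{prop}\label{prop:lower}
For all large primes $N$ and all $p\not\equiv0\bmod N$ we have $\deg F_0=DN$ and $\cR_p\ne0$. If $h$ is algebraic, then
\begin{equation}\label{eq:lower}
\prod_{p=1}^{N-1}|\cR_p|\ge e^{-CN^3}.
\end{equation}
\end{prop}

\begin{proof}
We first treat $\xi$ and the entries of all $h_\gamma$ as independent indeterminates over $\ZZ[\zeta]$. The degree bounds of Lemma \ref{lem:degree} remain valid, since their proof only uses that $h_{\pm\gamma_0}$ are invertible. We reduce modulo $1-\zeta$, with residue field $\mathbb F_N$.

The matrix $\mathsf U$ and the factors $\zeta^{jk}$ reduce to the identity. Since $(\mathsf S-1)^N=\mathsf S^N-1=0$ over $\mathbb F_N$, there is a basis in which $\mathsf S$ is triangular with ones on the diagonal. In this basis $h_N(z)$ is block triangular, with $N$ diagonal blocks $h(z)$. Writing $P^\circ=\sum_\gamma c_\gamma(E)z^\gamma$, we obtain
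\[
\det(E-h_N(z))\equiv P^\circ(E,z)^N,\qquad\text{that is,}\qquad P(E,Z)\equiv\sum_\gamma c_\gamma(E)^NZ^\gamma .
\]
The operator $\mathcal D_u$ multiplies $Z^{(j,k)}$ by $k+uj\equiv(k+uj)^N$. So at $Z_1=\xi^N$, each coefficient of $P$ and $\mathcal D_uP$ is congruent to the $N$-th power of the corresponding coefficient of $P^\circ$ and $\mathcal D_uP^\circ$ at $z_1=\xi$. A resultant is an integer polynomial in the coefficients, and it is multiplicative in each argument. Therefore
\begin{equation}\label{eq:cong}
F_0\equiv(F_0^\circ)^N,\qquad F_u\equiv(F_u^\circ)^N,\qquad\cR_p\equiv(\cR^\circ)^{N^2}\pmod{1-\zeta}.
\end{equation}

Now substitute the actual values. Let $\mathcal O\subset\CC$ be the ring generated by $\xi$, the entries of the $h_\gamma$, and the inverses of $\cR^\circ$ and of the leading coefficient of $F_0^\circ$. By the Nullstellensatz it maps homomorphically into a number field, with finitely generated image. Hence only finitely many primes are invertible in $\mathcal O$. Let $N$ be any other odd prime. Then $N$ is not invertible in the integral extension $\mathcal O[\zeta]$. Neither is $1-\zeta$, because $N$ is a unit multiple of $(1-\zeta)^{N-1}$. By \eqref{eq:cong}, $\cR_p$ and the coefficient of $E^{DN}$ in $F_0$ are congruent to units modulo $1-\zeta$. They are therefore non-zero.

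Finally, $\mathcal N=\prod_p\cR_p$ is invariant under $\zeta\mapsto\zeta^j$ for $j\not\equiv0$. It is thus a polynomial with integer coefficients in $\xi^{\pm1}$ and the entries of the $h_\gamma$, of degree at most $CN^3$ in these entries. Let $h$ be algebraic, let $\mathbb K$ be the number field generated by $\xi$ and the entries, and let $a\in\mathbb N$ be a common denominator of the entries. Then $a^{CN^3}\mathcal N$ is a non-zero algebraic integer in $\mathbb K$, if $C$ is an integer. The proof of \eqref{eq:had} does not use self-adjointness, so every conjugate of this integer is at most $e^{C'N^3}$ in modulus. Its norm is at least $1$ in modulus, and \eqref{eq:lower} follows.
\end{proof}

\section{Almost rational frequencies}\label{sec:almost}

Throughout this section we fix a window and write $h$ for $h^{[M]}$. Constants may depend on the window.

\subsection{From a set of positive measure to rational frequencies}

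\begin{prop}\label{prop:flat}
Suppose that $|\cA|>0$. There are an interval $J'\subset J$ and $c_0>0$ with the following property. For every $K>0$ and all sufficiently large primes $N$, at least $c_0N$ residues $p\not\equiv0$ satisfy $2p/N\in\tilde I+2\ZZ$ and
\begin{equation}\label{eq:flat}
\int_{J'}\Phi(E,2p/N)\,dE\le e^{-KN}.
\end{equation}
\end{prop}

\begin{proof}
Let $E_0$ be the center of $J$. For $\ell\in\mathbb N$ put $\varphi_\ell(E)=e^{-\ell(E-E_0)^2}$ and $f_\ell(\alpha)=\int_J\varphi_\ell(E)\Phi(E,\alpha)\,dE$.

\emph{Step 1.} We construct a trigonometric polynomial $g_\ell(\alpha)$ of period $2$ and degree at most $C\ell^2$ such that
\begin{equation}\label{eq:approx}
|g_\ell|\le C\ell\ \text{ on }\RR,\qquad|f_\ell-g_\ell|\le Ce^{-c_1\ell}\ \text{ on }\tilde I.
\end{equation}
By \eqref{eq:weyl}, the trace of a product of $C\ell$ factors $H$ or $H^{\pm\delta}$ is such a trigonometric polynomial. We treat the two non-constant terms of $\Phi$ separately.

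Let $X=(H^{-\delta}-E)(H^\delta-E)$ with $E\in J$. There is $C_0$ with $0\le X\le C_0$ for all $\alpha\in\RR$, and $X\ge c$ for $\alpha\in\tilde I$. The polynomial $\log C_0-\sum_{i=1}^\ell(1-X/C_0)^i/i$ has norm at most $C\ell$ for all $\alpha$. It differs from $\log X$ by at most $Ce^{-c\ell}$ when $\alpha\in\tilde I$. This takes care of $\cL(E,\delta)$.

Let $[-R,R]$ contain $\Sigma(\alpha)$ for all $\alpha$, and put $G_\ell(v)=\int_\RR\varphi_\ell(v-s)\log|s|\,ds$. The Gaussian tails outside $J$ are exponentially small, so
\[
\int_J\varphi_\ell(E)\cL(E,0)\,dE=\htr G_\ell(H)+O(e^{-c\ell}).
\]
The function $G_\ell$ is entire, with $|G_\ell(v)|\le Ce^{\ell|\Im v|^2}$ for $|v|\le2R$. By Cauchy's estimates, its Taylor polynomial of degree $C\ell$ approximates it on $[-R,R]$ within $Ce^{-\ell}$. This proves \eqref{eq:approx}.

\emph{Step 2.} Let $\omega_y$ be the Poisson integral, at height $y>0$, of the indicator function of $\cA+2\ZZ$. We claim that for real $\alpha$
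\begin{equation}\label{eq:twoconst}
|g_\ell(\alpha)|\le C\ell\exp\big(C_1\ell^2y-c_1\ell\,\omega_y(\alpha)\big).
\end{equation}
Indeed, $v=\log|g_\ell/(C\ell)|$ is subharmonic in $\CC$, and $v\le C_1\ell^2|\Im\alpha|$ there. Since $f_\ell=0$ on $\cA$, we have $v\le-c_1\ell$ on $\cA+2\ZZ$. The Poisson inequality in the upper half-plane gives $v(\alpha+iy/2)\le C_1\ell^2y/2-c_1\ell\,\omega_{y/2}(\alpha)$. We apply it once more in the half-plane $\Im\alpha<y/2$. The semigroup property of the Poisson kernel then gives \eqref{eq:twoconst}.

Put $a=|\cA|/4$ and $y=c_1a/(2C_1\ell)$. Let $\ell$ be large and $\omega_y(\alpha)\ge a$. Then $\alpha$ is within $Cy$ of $\cA+2\ZZ$, so it lies in $\tilde I+2\ZZ$. By \eqref{eq:approx} and \eqref{eq:twoconst}, $f_\ell(\alpha)\le e^{-c_1a\ell/3}$. Let $J'\subset J$ be an interval centered at $E_0$ on which $(E-E_0)^2\le c_1a/6$. Since $\Phi\geq0$,
\[
\int_{J'}\Phi(E,\alpha)\,dE\le e^{-c_1a\ell/6}.
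\]

\emph{Step 3.} Take $\ell=\ell_0N$ with a fixed integer $\ell_0\ge6K/(c_1a)$, so that $Ny$ does not depend on $N$. If $\chi_j$ are the Fourier coefficients of the indicator function of $\cA+2\ZZ$, then
\[
\frac1N\sum_{p=0}^{N-1}\omega_y(2p/N)=\sum_{j\in\ZZ}\chi_{jN}\,e^{-\pi|j|Ny}\longrightarrow\chi_0=2a\qquad(N\to\infty)
\]
by the Riemann--Lebesgue lemma. As $\omega_y\le1$, at least $aN/2$ non-zero residues satisfy $\omega_y(2p/N)\geq a$ when $N$ is large. For these, \eqref{eq:flat} holds by Step 2.
\end{proof}

\subsection{Touching bands}
A double real zero of a real function can be pushed off the real axis by a perturbation, unless the perturbation also vanishes at that point. We need the following quantitative version.

\begin{lemm}\label{lem:double}
Let $f(x,y)$ be a trigonometric polynomial, real on $\RR^2$, which has degree exactly $n/2$ in $x$ for every real $y$. Suppose that its derivatives of order at most three are bounded by $B$ for complex $|x|\le1$ and real $y$. Let $0<\eta<1/2$, and suppose that for real $y$ every zero of $f(\cdot,y)$ satisfies $|\Im x|\le\eta$ or $|\Im x|\ge1$. If $f(0,0)=f_x(0,0)=0$, then $|f_y(0,0)|\le C_nB\sqrt\eta$.
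\end{lemm}

\begin{proof}
Suppose that $a=f_y(0,0)\ne0$. Replacing $y$ by $-y$ if necessary, we may assume that $af_{xx}(0,0)\ge0$. Let $0<y\le y_0:=|a|/(2B)$. Then $f(0,y)$ has the sign of $a$, and
\[
|f(0,y)|\ge\tfrac34|a|y,\qquad|f_x(0,y)|\le By,\qquad|f_{xx}(0,y)-f_{xx}(0,0)|\le By.
\]
Since $|a|\le B$, at the point $(0,y)$ we obtain
\begin{equation}\label{eq:logder}
-\partial_x^2\log f=(f_x/f)^2-f_{xx}/f\le4B^2/a^2.
\end{equation}
Let $x_1,\dots,x_n$ be the zeros of $f(\cdot,y)$ modulo $2\pi$, chosen with $|\Re x_i|\le\pi$. Then $f(\cdot,y)$ is a multiple of $\prod_i\sin((x-x_i)/2)$. The left side of \eqref{eq:logder} therefore equals
\[
\sum_i\frac1{4\sin^2(x_i/2)}=\sum_i\Re x_i^{-2}+O_n(1).
\]
The function $\mu(y)=\min_i|x_i|$ is continuous, and $\mu(0)=0$.

Suppose that $\mu(y)=2\eta$ for some $y\in(0,y_0]$. Zeros with $|\Im x_i|\le\eta$ then satisfy $\Re x_i^{-2}\ge\frac12|x_i|^{-2}$, and the others contribute $O(1)$. So \eqref{eq:logder} gives $\eta^{-2}\le C_nB^2/a^2$, which is more than we need. Otherwise $\mu(y_0)<2\eta$. Then $\frac34|a|y_0\le|f(0,y_0)|\le2B\eta$, that is, $a^2\le6B^2\eta$.
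\end{proof}

\begin{prop}\label{prop:upper}
Let $h$ satisfy Assumption \ref{ass}, and let $J'\subset J$ be an interval. There are $K_0,N_0,c>0$ such that, if $N\ge N_0$, $K\geq K_0$, $p\not\equiv0$, $2p/N\in\tilde I+2\ZZ$ and \eqref{eq:flat} holds, then
\[
|\cR_p|\le e^{-cKN^2}.
\]
\end{prop}

\begin{proof}
\emph{Step 1: the central roots are close to the unit circle.}
Let $\psi=t_{md+r}\ge0$ be the largest exponent below $\delta$. By \eqref{eq:Phirat} and \eqref{eq:flat}, the integral of $\psi$ over $J'\times\{|Z_1|=1\}$ is at most $e^{-KN}$. After division by the leading coefficient, the coefficients of $Z_2^{md}P$ have size and Lipschitz constant at most $e^{CN}$ on this set, and $|Y_i|^{\pm1}\le e^{CN}$. By Ostrowski's theorem on the variation of roots \cite[\S VIII.2]{Bh}, $\psi$ is H\"older continuous with exponent $1/n$ and constant $e^{CN}$. Its integral is thus at least $e^{-CN}(\sup\psi)^{2n+1}$. For $K\ge K_0$ we conclude that
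\[
N\psi\le\eta:=e^{-cKN}.
\]
So for $E\in J'$ and $|Z_1|=1$, exactly $2r\ge2$ roots satisfy $|\log|Y_i||\le\eta$. The others satisfy $|\log|Y_i||\ge\delta N\ge1$.

\emph{Step 2: there are many band edges.}
For $|z_2|=1$ let $e_1(z_2)\le\dots\le e_{mN}(z_2)$ be the eigenvalues of $h_N(\xi,z_2)$. They are $C$-Lipschitz and depend only on $z_2^N$, so each oscillates by at most $C/N$. By Step 1, every $E\in J'$ is an eigenvalue of $h_N(\xi,z_2)$ for some $z_2$ with $|\log|z_2||\le1/N$. This matrix is within $C/N$ of the Hermitian matrix $h_N(\xi,z_2/|z_2|)$. Hence $E$ is within $C/N$ of $\max e_j$ for some $j$. It follows that $J'$ contains at least $c_2N$ distinct numbers of the form $E_*=\max e_j$.

Let such a maximum be attained at $z_2$, and put $Y_*=z_2^N$. Then
\[
P=\partial_{Z_2}P=0\quad\text{at }(E_*,\xi^N,Y_*).
\]
If the eigenvalue is simple, this holds because $e_j$ is smooth and stationary at $z_2$. If it is multiple, it holds because the determinant has zero differential at matrices of corank at least two. In particular $F_0(E_*)=0$.

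\emph{Step 3: the other derivative is small as well.}
By Step 1, Lemma \ref{lem:double} applies to $f(x,y)=P(E_*,\xi^Ne^{iy},Y_*e^{ix})$ with $B=e^{CN}$. It gives $|\mathcal D_uP|\le e^{CN}\sqrt\eta$ at $(E_*,\xi^N,Y_*)$. The remaining factors in \eqref{eq:Fu} are at most $e^{CN}$, so
\[
|F_u(E_*)|\le e^{CN}\sqrt\eta .
\]
By Proposition \ref{prop:lower}, $F_0$ has degree $DN$. Let $a_0$ be its leading coefficient and $E_1,\dots,E_{DN}$ its zeros. Then $\cR_p=a_0^{DN}\prod_iF_u(E_i)$. For every $i$ we have $|F_u(E_i)|\le e^{CN}\max(1,|E_i|)^{DN}$, and Jensen's formula gives $|a_0|\prod_i\max(1,|E_i|)\le e^{CN}$. Using the better bound at the $c_2N$ zeros $E_*$, we obtain
\[
|\cR_p|\le e^{CN^2}\eta^{c_2N/2}.
\]
This is the claim, after increasing $K_0$.
\end{proof}

\section{Cantor spectrum}\label{sec:cantor}

\begin{proof}[Proof of Theorem \ref{theo:main}]
By \eqref{eq:perfect} and Proposition \ref{prop:window}, it suffices to show that the closed exceptional set $\cA$ of each window has measure zero in case (i), and empty interior in case (ii).

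Let $h$ be algebraic and suppose that $|\cA|>0$. Fix $K\geq K_0$ and take a large prime $N$. By Propositions \ref{prop:flat} and \ref{prop:upper}, $|\cR_p|\le e^{-cKN^2}$ for at least $c_0N$ residues $p$. For the others we use \eqref{eq:had}. Together with \eqref{eq:lower} this gives
\[
e^{-CN^3}\le\prod_{p=1}^{N-1}|\cR_p|\le e^{CN^3-c_0cKN^3}.
\]
The constants do not depend on $K$, so this is false for large $K$.

Now let $h$ be arbitrary, and suppose that $\cA$ has interior. Then $\cA$ contains a frequency $2p/N$ with $N$ as large as we please and $p\not\equiv0$. At this frequency \eqref{eq:flat} holds with $J'=J$ for every $K$. Proposition \ref{prop:upper} gives $\cR_p=0$, which contradicts Proposition \ref{prop:lower}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:family}]
Fix $\alpha\in\Omega$ and bring all $h^\lambda$ to normal form by one substitution. Section \ref{sec:basic} applies to every $\lambda$, and in particular \eqref{eq:perfect} holds. We write $\Phi(E,\lambda)$ for the function of Lemma \ref{lem:Phi}. As in Proposition \ref{prop:window}, the parameters for which the spectrum has interior are covered by countably many sets
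\[
\mathcal Z=\{\lambda\in B:\Phi(\cdot,\lambda)=0\text{ on }J\}.
\]
Here $B$ is an open ball, $M$ and $\delta$ are fixed, and $H^\delta-E$ is invertible with index $r\ge1$ on $J\times B$.

For real $\varphi\in C_c^\infty(\operatorname{int}J)$, the function $f_\varphi(\lambda)=\int\varphi(E)\Phi(E,\lambda)\,dE$ is smooth on $B$, because $\varphi*\log|\cdot|$ is smooth. It vanishes on $\mathcal Z$. Let $\varphi$ run through a countable dense family. A point of $\mathcal Z$ at which some $f_\varphi$ vanishes only to finite order lies on one of the countably many smooth hypersurfaces $\{\partial^\beta f_\varphi=0,\ \nabla\partial^\beta f_\varphi\ne0\}$. It remains to show that there is no $\lambda_0\in B$ at which all $f_\varphi$ vanish to infinite order.

Suppose there is such a point, and let $E_0$ be the center of $J$. Using the principal branch of the logarithm, put
\[
\Psi(E,\lambda)=\htr\log\big(i(H-E)\big)-\tfrac12\htr\log\big((H^{-\delta}-E)(H^\delta-E)\big)+r\delta .
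\]
For small $\varrho>0$ this function is holomorphic on the convex set where $|E-E_0|<2\varrho$, $|\lambda-\lambda_0|<\varrho$ and $|\Im\lambda|<c\Im E$. It is bounded there by $C(\Im E)^{-2}$. For real $\lambda$, the boundary value of $\Re\Psi$ on the real axis is $\Phi$. By Cauchy's estimates, the Taylor coefficients in $\Psi=\sum_\beta\Psi_\beta(E)(\lambda-\lambda_0)^\beta$ satisfy
\begin{equation}\label{eq:Psi}
|\Psi_\beta(E)|\le C^{|\beta|+1}|\Im E|^{-|\beta|-2}.
\end{equation}
For $\varphi$ supported in $|E-E_0|<2\varrho$, Stokes' formula with an almost analytic extension of $\varphi$ allows us to differentiate $f_\varphi$ under the boundary value. Hence the distributional boundary value of every $\Re\Psi_\beta$ is zero.

By the reflection principle, $\Psi_\beta$ extends holomorphically to the disc $|E-E_0|<2\varrho$, is purely imaginary on the real axis, and still satisfies \eqref{eq:Psi}. On the circle $|E-E_0|=\varrho$ we have $|(E-E_0)^2-\varrho^2|=2\varrho|\Im E|$. The maximum principle for $((E-E_0)^2-\varrho^2)^{|\beta|+2}\Psi_\beta$ thus gives $|\Psi_\beta|\le C^{|\beta|+1}$ for $|E-E_0|\le\varrho/2$.

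The Taylor series therefore continues $\Psi$ to a full neighborhood of $(E_0,\lambda_0)$, and its real part vanishes at real points. So $\Phi=0$ near $(E_0,\lambda_0)$. By Lemma \ref{lem:Phi}(c), the spectrum contains an interval for all $\lambda$ near $\lambda_0$. Some of these $h^\lambda$ are algebraic and satisfy Assumption \ref{ass}, which contradicts $\alpha\in\Omega$.
\end{proof}

\section{Cantor spectrum for the Dirac-Harper Hamiltonian}\label{sec:DH}

The operator \eqref{eq:DH} has the form \eqref{eq:H} with $\alpha=1/L$ and $x=\vartheta$. Its symbol is supported in the square with vertices $(\pm1,0)$, $(0,\pm1)$, and is algebraic when $w_0,w_1,e^{2\pi i\theta}$ are. The admissible triples form an open set of full measure, in which the rational triples are dense. Theorem \ref{theo:DH} therefore follows from Theorems \ref{theo:main} and \ref{theo:family} and the next proposition.

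\begin{prop}
For admissible $(w_0,w_1,\theta)$ the symbol of \eqref{eq:DH} satisfies Assumption \ref{ass}, with $\gamma_0=(1,0)$.
\end{prop}

\begin{proof}
In this proof we write $s=z_1+z_1^{-1}$, $c=z_2+z_2^{-1}$, $\kappa=\cos2\pi\theta$, $\varsigma=\sin2\pi\theta$ and $\Delta=w_0^2-w_1^2$. The symbols of $K_\theta$, $w_0U$ and $w_1U^\pm$ are $k_1-ik_2$, $a$ and $b\pm\beta$, where
\[
k_1=1+\kappa c,\quad k_2=\varsigma c,\quad a=\frac{w_0(1+s)}3,\quad b=\frac{w_1(2-s)}6,\quad\beta^2=\frac{w_1^2(4-s^2)}{12}.
\]
Expanding the determinant gives $P^\circ=Q(E,s,c)$, with the quartic polynomial
\[
Q=(E^2+a^2-k_1^2-k_2^2-b^2-\beta^2)^2-4(aE+bk_1)^2+4\beta^2(a^2-b^2-k_2^2).
\]
In terms of $\sigma=s/3$, its homogeneous part of degree four is
\begin{gather*}
Q_4=(E^2-c^2)^2-q\sigma^2+\Delta^2\sigma^4,\\
q=(2w_0^2-w_1^2)E^2-4\kappa w_0w_1cE+2\big(w_0^2+(\kappa^2-\varsigma^2)w_1^2\big)c^2 .
\end{gather*}
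The characteristic polynomial of $h_{(1,0)}$ is $Q_4$ at $\sigma=1/3$, $c=0$. Its roots are non-zero because $\Delta\neq0$. They are distinct because $(2w_0^2-w_1^2)^2-4\Delta^2=w_1^2(4w_0^2-3w_1^2)\neq0$. This is (B).

Suppose that (A) fails. The map $(E,z)\mapsto(E,s,c)$ is finite, so there is an algebraic curve in $\CC^3$ on which
\[
Q=(s^2-4)Q_s=(c^2-4)Q_c=0.
\]
Choose a branch of it that goes to infinity, with limit $(E:\sigma:c)$ on the projective curve $Q_4=0$.

\emph{Case 1: $\sigma\ne0$.} We have $4\Delta^2Q_4=(2\Delta^2\sigma^2-q)^2-q_+q_-$, where $q_\pm=q\pm2\Delta(E^2-c^2)$ are given by
\begin{align*}
q_+&=(4w_0^2-3w_1^2)E^2-4\kappa w_0w_1cE+4\kappa^2w_1^2c^2,\\
q_-&=w_1^2E^2-4\kappa w_0w_1cE+4(w_0^2-\varsigma^2w_1^2)c^2 .
\end{align*}
By admissibility the coefficients of $E^2$ and $c^2$ in both forms are non-zero, as are their discriminants $-48\kappa^2w_1^2\Delta$ and $-16\varsigma^2w_1^2\Delta$. On the branch $s\to\infty$, so $Q_s=0$, and $\partial_\sigma Q_4=0$ at the limit point. There we get $q=2\Delta^2\sigma^2\ne0$, so exactly one of $q_\pm$ vanishes. This forces $c\neq0$. Hence $Q_c=0$ on the branch, and $\partial_cQ_4=0$ at the limit point. The form $q_\pm$ that vanishes there thus has zero $c$-derivative. This is impossible, since $q_\pm(E,\cdot)$ has simple roots when $E\ne0$ and no non-zero root when $E=0$.

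\emph{Case 2: $\sigma=0$.} Then $E=\pm c\neq0$ at the limit point. Both $E$ and $c$ are unbounded on the branch. So $Q_c=0$, and differentiating $Q=0$ along the branch gives $Q_E=0$. Thus the branch lies in the singular locus of the surface $Q=0$, or in that of one of its sections $s=2$, $s=-2$.

Use the local coordinates $\varepsilon=1/c$, $\hat s=s/c$ and $e=\pm E/c-1$ at the limit point. Then
\[
\varepsilon^4Q=4(e-\kappa\varepsilon)^2-4G(\hat s,\varepsilon)+\text{terms of order at least three},
\]
where $G$ is the quadratic form with $G(s,1)=(a\pm\kappa b)^2+\varsigma^2\beta^2$. The discriminant of $G$ is a non-zero constant times $\varsigma^2w_1^2\big(w_1^2-(w_0\mp\kappa w_1)^2\big)$, and
\[
G(2,1)=w_0^2,\qquad G(-2,1)=\tfrac19(w_0\mp2\kappa w_1)^2 .
\]
These three numbers are non-zero by admissibility. So the surface and both sections have a non-degenerate double point at the limit point. Such a singularity is isolated, which is a contradiction.
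\end{proof}

\begin{rem}\label{rem:ac}
In the anti-chiral limit $w_1=0$, $w_0>0$, the operator \eqref{eq:DH} is a direct sum of two $2\times2$ operators with $P^\circ=(E\mp a)^2-(1+2\kappa c+c^2)$. Condition (B) holds at $\gamma_0=(0,1)$, where the eigenvalues are $\pm1$. At a critical point $c\in\{2,-2,-\kappa\}$. If $2\theta\notin\ZZ$, then $1+2\kappa c+c^2\neq0$ for these values, which forces $z_1=\pm1$. So (A) holds, and Theorems \ref{theo:main} and \ref{theo:family} apply to both summands. This complements the case $2\theta\in\ZZ$ treated in \cite{BGW}.
\end{rem}

\begin{rem}
The theorems also apply to Schr\"odinger operators on a strip of any width,
\[
(H\psi)_n=\psi_{n+1}+\psi_{n-1}+V(e^{2\pi i(x+n\alpha)})\psi_n ,
\]
with a non-constant Hermitian trigonometric polynomial $V$. Suppose that the top coefficient of $V$ has distinct non-zero eigenvalues, which is (B). Let $\chi(\mu,z_1)=\det(\mu-V(z_1))$, and suppose that $d\chi\neq0$ at every zero of $\chi$ in $\CC\times\CC^*$. We have $P^\circ=\chi(E-z_2-z_2^{-1},z_1)$, so at a critical point $\chi=\partial_{z_1}\chi=0$ and $z_2=\pm1$. No eigenvalue of $V$ is constant, so there are finitely many such points, and (A) holds.
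\end{rem}

\end{document}
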